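\documentclass{amsart}
\usepackage{amsmath,amssymb,array}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ed}{ed}

\begin{document}

\title[The largest finite subgroups of Cremona groups]{The largest finite subgroups of Cremona groups over number fields and $p$-adic fields}
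\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group acting faithfully on a rationally connected variety of dimension $n$ over a number field of degree $D$ has order at most $(768n^2D)^{250n}$, and we prove a similar bound over $p$-adic fields. In particular, the largest finite subgroup of the Cremona group $\Cr_n(\Q)$ has order $n^{\Theta(n)}$, as does the largest finite subgroup of $\GL_n(\Q)$. For every $n$ we also find the exact largest order over all sufficiently large cyclotomic fields, and over $\Q_p$ for all sufficiently large $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

How many symmetries can a rational variety have over a given field? The group $\PGL_2(\Q)$ contains the dihedral group $\mathfrak{D}_6$ of order $12$, so the group
\begin{equation}\label{eq1.1}
(\mathfrak{D}_6)^n\rtimes\mathfrak{S}_n
\end{equation}
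of order $12^nn!$ acts on $(\PP^1)^n$ over every field of characteristic zero. Over $\Q(\zeta_w)$ the same variety carries an action of the group
\begin{equation}\label{eq1.2}
(\mathfrak{D}_w)^n\rtimes\mathfrak{S}_n
\end{equation}
of order $(2w)^nn!$. Thus the answer depends on the roots of unity in the field. Vikulova~\cite{Vik} worked out this dependence completely for automorphisms of smooth cubic surfaces. In characteristic zero the largest group has order $648$ when the field contains $\zeta_3$, and order $120$ when it does not.

We consider this question for all rationally connected varieties of a given dimension at once. This includes the finite subgroups of the Cremona group $\Cr_n(\F)=\Bir(\PP^n_{\F})$. The model result is Minkowski's bound for finite subgroups of $\GL_n(\Q)$, whose size is $n^{O(n)}$. Serre~\cite{Ser} found a bound of this kind for $\Cr_2$ and asked about higher rank. The existence of some bound was proved by Prokhorov and Shramov, assuming the boundedness of Fano varieties, which Birkar later established.

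\begin{theorem}[{\cite{PS}, Theorem~1.4, and~\cite{Bir}}]\label{t1}
Let $X$ be a variety over a finitely generated field of characteristic zero. Then the orders of finite subgroups of $\Bir(X)$ are bounded.
\end{theorem}

The proof gives no explicit bound. In rank $2$ and $3$ explicit bounds were obtained by Abouelsaad and Zaitsev from the geometry of del~Pezzo surfaces and Fano threefolds.

\begin{theorem}[{\cite{Abo} and~\cite{Zai}}]\label{t2}
The largest finite subgroup of $\Cr_2(\Q)$ has order $432$. Every finite subgroup of $\Cr_3(\Q)$ has order less than $10^{17}$.
\end{theorem}

In arbitrary rank there are explicit results for one prime at a time. Koll\'ar and Zhuang~\cite{KZ} bounded the rank of an abelian $p$-subgroup of $\Cr_n(\F)$, and Haution~\cite{Hau} bounded the exponent of a $p$-subgroup of $\Cr_n(\Q)$. These results do not restrict the prime $p$ itself.

Our main result is an explicit bound in every dimension, which is optimal up to the constant in the exponent. The field enters it through a single number. For $m\geqslant2$ let $\Gamma_m(\F)\subset(\Z/m\Z)^*$ be the Galois group of $\F(\zeta_m)$ over $\F$. All logarithms are to base~$2$.

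\begin{definition}\label{d1}
Let $\F$ be a field of characteristic zero. We denote by $h(\F)$ the least positive integer $h$ with the following property: for every $m\geqslant2$, at least $\sqrt m$ elements of $\Z/m\Z$ are sums of at most $h\log m$ elements of $\Gamma_m(\F)\cup-\Gamma_m(\F)$. The empty sum is allowed. If there is no such integer, we put $h(\F)=\infty$.
\end{definition}

\begin{theorem}\label{t3}
Let $X$ be a rationally connected variety of dimension $n\geqslant1$ over a field $\F$ of characteristic zero, and let $G\subset\Bir(X)$ be a finite group. Then
$$
|G|\leqslant\bigl(128\,n^2h(\F)\bigr)^{250n}.
$$
\end{theorem}

The number $h(\F)$ is easy to estimate for the usual arithmetic fields.

\begin{corollary}\label{c1}
Let $X$, $n$, $\F$ and $G$ be as in Theorem~\ref{t3}.

{\rm (i)} Assume that the algebraic closure of $\Q$ in $\F$ has degree at most $D$. Then
$$
|G|\leqslant(768\,n^2D)^{250n}.
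$$
On the other hand, for all $n$ and $D$ there is a number field $\F$ of degree at most $D$ such that $\Cr_n(\F)$ has a finite subgroup of order at least $(2D)^nn!$.

{\rm (ii)} Assume that $\F$ is an extension of $\Q_p$ of degree $D$ with residue field $\mathbb{F}_q$. Then
$$
|G|\leqslant\bigl(768\,n^2\max(D,q)\bigr)^{250n}.
$$

{\rm (iii)} If\/ $\F$ is a fixed finitely generated field of characteristic zero, or a fixed $p$-adic field, then the largest finite subgroup of $\Cr_n(\F)$ has order $n^{\Theta(n)}$ as $n\to\infty$.
\end{corollary}

When the field is large compared with the dimension, the same geometric argument gives the exact answer. Let $W(n)$ be the largest order of a finite subgroup of $\GL_n(\Z)$. One has $W(2)=12$, $W(3)=48$, and $W(n)=2^nn!$ for large~$n$ (see~\cite{Fri}).

\begin{theorem}\label{t4}
For every $n\geqslant1$ there is a number $w_0(n)$ with the following property. Let $w\geqslant w_0(n)$, and assume that one of the following holds:
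\begin{enumerate}
\item[{\rm (i)}] $w$ is even and $\F=\Q(\zeta_w)$;
\item[{\rm (ii)}] $w=p+1$ for a prime $p$, and $\F=\Q_p$.
\end{enumerate}
Then for every rationally connected variety $X$ of dimension $n$ over $\F$ and every finite group $G\subset\Bir(X)$ one has
$$
|G|\leqslant w^nW(n).
$$
Equality is attained by a subgroup of $\Cr_n(\F)$.
\end{theorem}

Theorem~\ref{t3} also applies to essential dimension (see~\cite{BR}). The idea of bounding it from below by means of finiteness properties of birational automorphism groups was used by Reichstein~\cite{Rei}.

\begin{corollary}\label{c2}
For every finite group $G$ of order at least $4$ one has
$$
\ed_{\Q}(G)\geqslant\frac{\log|G|}{3000\log\log|G|}.
$$
\end{corollary}

Since $\ed_{\Q}(\mathfrak{S}_m)\leqslant m$, only the constant here can be improved. Table~\ref{tab1} summarizes our results on Cremona groups.

\begin{table}[ht]
\centering
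\setlength\extrarowheight{4pt}
\begin{tabular}{|c|c|}
\hline
Field $\F$ & Largest order of a finite subgroup of $\Cr_n(\F)$\\[2pt]
\hline
number field of degree $D$ & between $12^nn!$ and $(768n^2D)^{250n}$\\[2pt]
\hline
$\Q(\zeta_w)$, $w\geqslant w_0(n)$ even & $w^nW(n)$\\[2pt]
\hline
$\Q_p$ & between $12^nn!$ and $(768n^2p)^{250n}$\\[2pt]
\hline
$\Q_p$, $p+1\geqslant w_0(n)$ & $(p+1)^nW(n)$\\[2pt]
\hline
\end{tabular}
\vspace*{3mm}
\caption{The largest finite subgroups of Cremona groups}\label{tab1}
\end{table}

We have not optimized the constants, and for $n\leqslant3$ Theorem~\ref{t2} is much stronger than Theorem~\ref{t3}. We do not determine the exact largest order over $\Q$, and we do not treat positive characteristic. The classification of finite simple groups is used only in Lemma~\ref{l3}, on which Theorem~\ref{t4} does not depend.

As in~\cite{PS}, we argue by induction along an equivariant fibration, but we use neither the minimal model program nor the boundedness of Fano varieties. The classical termination of adjunction gives an invariant linear system with small Seshadri constants. The differentiation method of Ein, K\"uchle and Lazarsfeld~\cite{EKL} then gives an invariant fibration whose generic fibre has a small Hilbert function. Fibrations caused by small Seshadri constants were studied by Nakamaye~\cite{Nak} and by Hwang and Keum~\cite{HK}, and the use of chains of curves goes back to Nadel~\cite{Nad}. Lemma~\ref{l6} is a variant of their arguments. Finally, a nilpotent group acting on the fibre produces many linearly independent sections of small degree, and this bounds its order.

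The paper is arranged as follows. Section~\ref{s2} contains estimates for $h(\F)$ and the facts on finite groups that we need. The invariant fibration is constructed in~\S\,\ref{s3}. Nilpotent groups are bounded in~\S\,\ref{s4}, and large cyclotomic and $p$-adic fields are treated in~\S\,\ref{s5}. The results stated above are deduced in~\S\,\ref{s6}.

\subsection*{Notation}
All fields have characteristic zero, and all varieties are geometrically integral. A variety is called rationally connected if it is so over the algebraic closure of its field of definition. For a variety $X$ over $\F$, the group $\Bir(X)$ consists of the birational automorphisms defined over $\F$. We write $X_{\E}$ for the extension of scalars to a field $\E$, and we write line bundles additively. By $\zeta_m$ we mean a primitive $m$th root of unity. The groups $\mathfrak{S}_m$, $\mathfrak{A}_m$ and $\mathfrak{D}_m$ are the symmetric group, the alternating group and the dihedral group of order $2m$. Equivariant resolution of singularities and of indeterminacy is used freely.

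\section{Preliminaries}\label{s2}

We begin with the number $h(\F)$.

\begin{remark}\label{r1}
If $\F$ is algebraically closed in a field $\E$, then $\Gal(\overline{\E}/\E)$ surjects onto $\Gal(\overline{\F}/\F)$. Hence $\Gamma_m(\E)=\Gamma_m(\F)$ for all $m$, and $h(\E)=h(\F)$.
\end{remark}

\begin{lemma}\label{l1}
{\rm (i)} If the algebraic closure of $\Q$ in $\F$ has degree at most $D$, then $h(\F)\leqslant6D$.

{\rm (ii)} If\/ $\F$ is an extension of $\Q_p$ of degree $D$ with residue field $\mathbb{F}_q$, then $h(\F)\leqslant\max(6D,2q)$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset(\Z/m\Z)^*$ be a subgroup of index at most $D$, where $m\geqslant2$. We claim that every element of $\Z/m\Z$ is a sum of at most $6D\log m$ elements of $\Gamma\cup-\Gamma$. Put $A=\Gamma\cup-\Gamma\cup\{0\}$. This set generates $\Z/m\Z$. If $x_0,\dots,x_l$ is a shortest path in the corresponding Cayley graph, then the sets $x_{3i}+A$ are disjoint. Therefore,
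$$
l\leqslant\frac{3m}{|A|}\leqslant\frac{3Dm}{\varphi(m)}.
$$
If $m$ has $s$ distinct prime factors, then
$$
\frac{m}{\varphi(m)}\leqslant\prod_{i=1}^s\frac{i+1}{i}=s+1\leqslant2\log m.
$$
This proves the claim, and (i) follows.

For (ii), write $m=p^am'$ with $p\nmid m'$. One of the numbers $p^a$ and $m'$ is at least $\sqrt m$, and $\Gamma_m(\F)$ surjects onto both $\Gamma_{p^a}(\F)$ and $\Gamma_{m'}(\F)$. If $p^a\geqslant\sqrt m$, we apply the claim to $\Gamma_{p^a}(\F)$, whose index is at most $D$. If $m'\geqslant\sqrt m$, we use that $q\in\Gamma_{m'}(\F)$. Expansion in base $q$ writes every residue modulo $m'$ as a sum of at most $q(1+\log m')\leqslant2q\log m$ powers of~$q$.
\end{proof}

A \emph{subquotient} of a group is a quotient of one of its subgroups.

\begin{remark}\label{r2}
Let $G$ be a finite group acting faithfully on a rationally connected variety $X$ over $\F$. A subquotient $H/H'$ of $G$ acts faithfully on $X/H'$, which is a rationally connected variety over $\F$ of the same dimension.
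\end{remark}

\begin{theorem}[{\cite{KZ}, Corollary~11}]\label{t5}
A finite abelian $p$-group acting faithfully on a smooth projective rationally connected variety of dimension $n$ over a field of characteristic zero has rank at most $pn/(p-1)$.
\end{theorem}

The next two lemmas reduce Theorem~\ref{t3} to nilpotent groups. The first of them is well known.

\begin{lemma}\label{l2}
Let $R$ be a finite solvable group with Fitting subgroup $N$. Then $|R|\leqslant|N|^4$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the Frattini subgroup of $R$. By a theorem of Gasch\"utz (see~\cite{Hup}, Ch.~III, \S\,4), the group $N/\Phi$ is a direct sum of irreducible $R$-modules $V_i$ over finite prime fields, and $R/N$ acts faithfully on this sum. By the theorem of P\'alfy~\cite{Pal} and Wolf~\cite{Wol}, a solvable irreducible subgroup of $\GL(V_i)$ has order at most $|V_i|^{9/4}$. Hence $|R/N|\leqslant|N|^{9/4}$.
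\end{proof}

\begin{lemma}\label{l3}
Let $G$ be a finite group, and let $n\geqslant1$. Assume that every nilpotent subquotient of $G$ has order at most $B$, and that for every prime $p$ every elementary abelian $p$-subquotient of $G$ has rank at most $pn/(p-1)$. Then
$$
|G|\leqslant B^{14}(8n)^{18n}.
$$
\end{lemma}

\begin{proof}
Let $R$ be the largest solvable normal subgroup of $G$. By Lemma~\ref{l2} we have $|R|\leqslant B^4$. The socle of $G/R$ is a product $S_1\times\dots\times S_r$ of nonabelian simple groups, and its centralizer in $G/R$ is trivial. Every finite simple group is generated by two elements (see~\cite{AG}), so $|\Aut(S_i)|\leqslant|S_i|^2$. Therefore,
\begin{equation}\label{eq2.1}
|G/R|\leqslant r!\,\prod_{i=1}^r|S_i|^2.
\end{equation}
Each $S_i$ contains an involution, so $r\leqslant2n$ and $r!\leqslant(2n)^{2n}$.

If $S_i$ is not alternating, then it has a Sylow subgroup $P_i$ with $|S_i|\leqslant|P_i|^5$. This is seen from the list of orders in~\cite{Atl}: one takes the Sylow subgroup in the defining characteristic for a group of Lie type, and a Sylow subgroup of largest order for a sporadic group. The product of these $P_i$ is nilpotent. Hence the product of the nonalternating factors has order at most $B^5$.

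Let $\mathfrak{A}_{k_1},\dots,\mathfrak{A}_{k_s}$ be the alternating factors. Their product contains an elementary abelian $3$-group of rank $\sum\lfloor k_i/3\rfloor$. Since $k_i\leqslant5\lfloor k_i/3\rfloor$, we get $\sum k_i\leqslant8n$. So this product has order at most $(8n)^{8n}$. It remains to substitute these estimates into~\eqref{eq2.1}.
\end{proof}

\section{Short curves and invariant fibrations}\label{s3}

In this section $\Omega$ is an algebraically closed field of characteristic zero.

\begin{definition}\label{d2}
Let $Z$ be a smooth projective variety over $\Omega$, let $L$ be a nef line bundle on $Z$, and let $b$ be a positive integer. A \emph{$b$-short family} on $(Z,L)$ consists of a variety $S$, a closed subscheme $\mathcal{C}\subset S\times Z$ flat over $S$ whose fibres $C_s$ are integral curves, and a dominant morphism $\sigma\colon S\to Z$, such that
$$
\sigma(s)\in C_s\qquad\text{and}\qquad L\cdot C_s<b\,\mult_{\sigma(s)}C_s
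$$
for all $s\in S(\Omega)$.
\end{definition}

The following lemma is the standard birationality criterion in terms of Seshadri constants (cf.~\cite{Laz}, \S\,5.1).

\begin{lemma}\label{l4}
Let $Z$ be a smooth projective variety of dimension $n\geqslant1$ over $\Omega$, and let $L$ be nef and big. If $(Z,L)$ has no $(2n+1)$-short family, then $|K_Z+L|$ defines a birational map onto its image.
\end{lemma}

\begin{proof}
Consider the pairs $(C,x)$, where $C\subset Z$ is an integral curve with a given Hilbert polynomial, $x\in C$, and $L\cdot C<(2n+1)\mult_xC$. They form a constructible subset of the universal curve over the Hilbert scheme. By assumption, none of these countably many sets dominates $Z$. This persists if we enlarge $\Omega$, so we may assume that $\Omega$ is uncountable. Then there is a subset $Z'\subset Z$, the complement of countably many proper closed subsets, such that $L\cdot C\geqslant(2n+1)\mult_xC$ for all $x\in Z'$ and all curves~$C$.

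Let $\pi$ be the blowup of two distinct points $x,y\in Z'$, with exceptional divisors $E_x$ and $E_y$. The classes $\pi^*L-(2n+1)E_x$ and $\pi^*L-(2n+1)E_y$ are nef. The class $\pi^*L-nE_x-nE_y$ is a combination of these two classes and $\pi^*L$ with positive coefficients, so it is nef and big. The Kawamata--Viehweg vanishing theorem gives
$$
H^1\bigl(\pi^*(K_Z+L)-E_x-E_y\bigr)=0.
$$
Thus $|K_Z+L|$ separates any two points of $Z'$, and so it is birational.
\end{proof}

For a section $\theta$ of a line bundle and an irreducible subvariety $Y$, let $\mult_Y\theta$ be the order of vanishing of $\theta$ at a general point of $Y$. At every point of $Y$ the order of vanishing is at least $\mult_Y\theta$.

\begin{lemma}[{cf.~\cite{EKL}, \S\,2}]\label{l5}
Let $U$ and $Z$ be smooth varieties over $\Omega$, with $U$ affine. Let $\theta$ be a nonzero section on $U\times Z$ of a line bundle pulled back from $Z$, and let $Y\subset U\times Z$ be an irreducible closed subset dominating $Z$. Assume that $\mathcal{D}\theta$ vanishes on $Y$ for every differential operator $\mathcal{D}$ on $U$ of order at most $j$. Then $\mult_Y\theta>j$.
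\end{lemma}

\begin{proof}
Let $(u,x)$ be a general point of $Y$. The projection $Y\to Z$ is smooth at this point, so the tangent space of $U\times\{x\}$ surjects onto the normal space of $Y$. The leading term of $\theta$ at $(u,x)$ is a nonzero form of degree $\mult_Y\theta$ on this normal space. Hence the restriction of $\theta$ to $U\times\{x\}$ vanishes at $u$ to order exactly $\mult_Y\theta$. By assumption this order exceeds $j$.
\end{proof}

\begin{lemma}\label{l6}
Let $Z$, $L$ and $b$ be as in Definition~\ref{d2}, and let $d=\dim Z\geqslant1$. Assume that a rational function on $Z$ which is constant on the general curve of every $b$-short family is constant. Then for all $t\geqslant1$ one has
$$
h^0(Z,tL)\leqslant\binom{d+dbt}{d}.
$$
\end{lemma}

\begin{proof}
Put $m=dbt$, and suppose that the inequality fails. Let $U\subset Z$ be a nonempty affine open subset. The bundle of $m$-jets of $tL$ has rank $\binom{d+m}{d}$, so the natural map from $H^0(Z,tL)\otimes\mathcal{O}_U$ to this bundle has a nonzero kernel. In other words, there is a nonzero section $\theta$ of $\mathrm{pr}_2^*(tL)$ on $U\times Z$ whose multiplicity along the diagonal $\Delta$ exceeds $m$.

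Among the irreducible closed subsets $Y\subset Z\times Z$ which contain $\Delta$ and satisfy
\begin{equation}\label{eq3.1}
\mult_Y\theta>m-bt(\dim Y-d),
\end{equation}
choose one of largest dimension. This is possible since $\Delta$ satisfies~\eqref{eq3.1}. As $Z\times Z$ does not satisfy~\eqref{eq3.1}, we have $\dim Y<2d$, and hence $\mult_Y\theta>bt$. Let $Z^\circ\subset Z$ be a dense open subset over which $\mathrm{pr}_2\colon Y\to Z$ is flat with reduced fibres. We regard the fibre $Y_x$ as a subset of $Z$. We obtain a morphism
$$
\psi\colon Z^\circ\to\mathrm{Hilb}(Z),\qquad x\mapsto Y_x.
$$
It is not constant: otherwise $Y_x$ would contain $Z^\circ$, because $x\in Y_x$ for all $x$, and we would have $Y=Z\times Z$. We will get a contradiction by showing that $\psi$ is constant on the general curve of every $b$-short family $(S,\mathcal{C},\sigma)$.

After shrinking $S$, we may assume that $\sigma$ is flat and $\sigma(S)\subset Z^\circ$. The scheme
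$$
Y\times_ZS=\{(u,s)\mid u\in Y_{\sigma(s)}\}
$$
is flat over $Y$ and over $S$, so each of its irreducible components $P$ dominates both. The scheme $P\times_S\mathcal{C}$ is irreducible, being flat over $P$ with irreducible fibres. Let $Y'$ be the closure of its image
$$
\{(u,y)\mid (u,s)\in P\text{ and }y\in C_s\text{ for some }s\}\subset Z\times Z.
$$
Then $Y'$ is irreducible and contains $Y$.

Let $\mathcal{D}$ be a differential operator on $U$ of order at most $\mult_Y\theta-bt$, and let $(u,s)\in P$ with $u\in U$. The restriction of $\mathcal{D}\theta$ to $\{u\}\times Z$ is a section of $tL$ which vanishes to order at least $bt$ at $\sigma(s)$. Since
$$
tL\cdot C_s<bt\,\mult_{\sigma(s)}C_s,
$$
this section vanishes on $C_s$. So $\mathcal{D}\theta$ vanishes on $Y'\cap(U\times Z)$, and Lemma~\ref{l5} gives
$$
\mult_{Y'}\theta>\mult_Y\theta-bt.
$$
If $Y'$ were larger than $Y$, it would therefore satisfy~\eqref{eq3.1}, contrary to the choice of $Y$. Hence $Y'=Y$.

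This holds for every component $P$, so $Y_{\sigma(s)}\subset Y_y$ for all $s\in S$ and $y\in C_s$. If $y\in Z^\circ$, then these two fibres are reduced and have the same Hilbert polynomial, so they coincide. Thus $\psi$ is constant on $C_s\cap Z^\circ$, as required.
\end{proof}

We can now construct the fibration. We describe it by the function field of its base and by its generic fibre.

\begin{proposition}\label{p1}
Let $X$ be a rationally connected variety of dimension $n\geqslant1$ over $\F$, and let $G\subset\Bir(X)$ be a finite group. Then there are a $G$-invariant field $\E$ with $\F\subset\E\subset\F(X)$, a smooth projective variety $Z$ over $\E$ of dimension $d\geqslant1$ with function field $\F(X)$, and a line bundle $L$ on $Z$, such that the following hold.
\begin{enumerate}
\item[{\rm (i)}] The kernel $G_0$ of the action of $G$ on $\E$ acts regularly on $Z$, and $L$ is $G_0$-linearized.
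\item[{\rm (ii)}] The system $|L|$ defines a birational morphism onto its image.
\item[{\rm (iii)}] For all $t\geqslant1$ one has $h^0(Z,tL)\leqslant(12nt)^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $X$ is smooth and projective and that $G$ acts regularly. Let $A$ be a very ample $G$-linearized line bundle on $X$. The variety $X_{\overline{\F}}$ is covered by a family of rational curves on which $K_X$ has negative degree. So $A+jK_X$ has no sections for large $j$. Let $j\geqslant0$ be the largest integer such that $|A+jK_X|$ is birational, and put $M=A+jK_X$. This bundle is $G$-linearized.

Let $\pi\colon X'\to X$ be an equivariant resolution of the base ideal of $|M|$, and let $L$ be the moving part of $\pi^*M$. Then $L$ is $G$-linearized, and $|L|$ is free and birational. We have
$$
H^0(X',K_{X'}+L)\subset H^0(X',K_{X'}+\pi^*M)=H^0(X,K_X+M),
$$
so $|K_{X'}+L|$ is not birational. Put $b=2n+1$. By Lemma~\ref{l4} there is a $b$-short family on $(X'_{\overline{\F}},L)$.

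Consider a $G$-invariant field $\E$ with $\F\subset\E\subsetneq\F(X)$ which is algebraically closed in $\F(X)$. Choose a smooth projective $G$-model of $\F(X)$ with equivariant morphisms to $X'$ and to a model of $\E$. The generic fibre $Z$ of the latter morphism is a smooth projective variety over $\E$. We keep the notation $L$ for the pullback of $L$ to $Z$. Call $\E$ \emph{admissible} if $(Z_{\overline{\E}},L)$ has a $b$-short family. This does not depend on the model: a general point $\sigma(s)$ lies in the locus where two given models are isomorphic, and proper transforms of curves have the same degree with respect to $L$. The field $\F$ is admissible.

Choose an admissible field $\E$ of largest transcendence degree over $\F$. Assertions (i) and (ii) hold by construction. Put $\Omega=\overline{\E}$, and let
$$
\mathcal{E}\subset\Omega(Z)=\Omega\otimes_{\E}\F(X)
$$
be the field of functions which are constant on the general curve of every $b$-short family on $(Z_\Omega,L)$. It is algebraically closed in $\Omega(Z)$. It differs from $\Omega(Z)$, since a $b$-short family exists. We claim that $\mathcal{E}=\Omega$.

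An automorphism of the scheme $Z_\Omega$ which lies over an automorphism of $\Omega$ and preserves $L$ carries $b$-short families to $b$-short families. Hence $\mathcal{E}$ is preserved by $\Gal(\Omega/\E)$. It is also preserved by $\widetilde g\otimes g$, where $g\in G$ and $\widetilde g$ is an extension of $g|_{\E}$ to $\Omega$. By Galois descent, $\mathcal{E}=\Omega\otimes_{\E}\E'$ for $\E'=\mathcal{E}\cap\F(X)$. The field $\E'$ is $G$-invariant, algebraically closed in $\F(X)$, and different from $\F(X)$.

After a change of model, the inclusion $\mathcal{E}\subset\Omega(Z)$ comes from a morphism $Z_\Omega\to B$. The general curves of a $b$-short family lie in its fibres. Base change of the family along $S\to Z_\Omega\to B$ to the geometric generic point of $B$, followed by the choice of an irreducible component, gives a $b$-short family on the geometric generic fibre. So $\E'$ is admissible. By the choice of $\E$ we get $\E'=\E$, which proves the claim.

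Now Lemma~\ref{l6} applies to $Z_\Omega$, and
$$
h^0(Z,tL)\leqslant\binom{d+dbt}{d}\leqslant\bigl(3(1+bt)\bigr)^d\leqslant(12nt)^d.
$$
This proves (iii).
\end{proof}

\begin{remark}\label{r3}
In Proposition~\ref{p1} the field $\E$ is the function field of a variety of dimension $n-d$ over $\F$. This variety is dominated by $X$, so it is rationally connected, and $G/G_0$ acts on it faithfully by birational automorphisms. The field $\F$ is algebraically closed in $\E$.
\end{remark}

\section{Nilpotent groups}\label{s4}

Here we bound the order of a nilpotent group in terms of the Hilbert function of a variety on which it acts.

\begin{lemma}\label{l7}
Let $Z$ be a projective variety over a field $\E$ with $h=h(\E)<\infty$. Let $N$ be a finite nilpotent group acting on $Z$, and let $L$ be an $N$-linearized line bundle such that $N$ acts faithfully on $H^0(Z,L)$. Put $t=\lfloor h\log|N|\rfloor$. Then
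$$
|N|\leqslant\Bigl(\sum_{j=0}^{t}h^0(Z,jL)\Bigr)^4.
$$
\end{lemma}

\begin{proof}
Put $\Omega=\overline{\E}$. Consider the graded domain $R=\bigoplus_{j\geqslant0}H^0(Z_\Omega,jL)$, and put $V=R_1$. Choose an automorphism $\iota$ of $\Omega$ which inverts all roots of unity; it need not fix $\E$. Let $R'=R\otimes_{\Omega,\iota}\Omega$. The character of the representation $R'_1$ of $N$ is obtained from that of $V$ by applying $\iota$, so $R'_1\simeq V^*$. Since $\Omega$ is algebraically closed, the algebra $Q=R\otimes_\Omega R'$ is a domain. Filter it by the subspaces
$$
Q_j=\bigoplus_{0\leqslant a,c\leqslant j}R_a\otimes R'_c.
$$
Then $Q_iQ_j\subset Q_{i+j}$, and $Q_1$ contains $V$, $V^*$ and $V\otimes V^*$. We have to show that $\dim Q_t\geqslant\sqrt{|N|}$.

Let $H\subset N$ be a nontrivial subgroup. We claim that $H$ has a normal subgroup $H'$, with $H/H'$ cyclic of order $m\geqslant2$, such that at least $\sqrt m$ characters of $H/H'$ occur in the representation $Q_{\lfloor h\log m\rfloor}$ of $H$. Since $V$ is faithful, it contains a nontrivial irreducible representation $U$ of $H$. There are two cases.

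Assume that $\dim U>1$. An irreducible representation of a nilpotent group is induced from a one-dimensional one. So $U$ is induced from a maximal subgroup $H'$, which is normal of prime index $m$. Then $\lambda\otimes U\simeq U$ for every character $\lambda$ of $H/H'$. Hence all $m$ characters of $H/H'$ occur in $U\otimes U^*\subset Q_1$.

Assume that $U$ is a character $\chi$ of order $m$, and put $H'=\ker\chi$. The representation $V$ is defined over $\E$. So for every $\gamma\in\Gamma_m(\E)$ the character $\chi^\gamma$ occurs in $V$, and $\chi^{-\gamma}$ occurs in $V^*$. Products of the corresponding eigenvectors are nonzero, because $Q$ is a domain. The claim now follows from Definition~\ref{d1}.

Applying the claim repeatedly, we obtain a chain
$$
N=H_0\supset H_1\supset\dots\supset H_r=\{1\},\qquad m_i=|H_{i-1}/H_i|,
$$
and sets $\mathcal{B}_i\subset Q_{\lfloor h\log m_i\rfloor}$ with $|\mathcal{B}_i|\geqslant\sqrt{m_i}$. The elements of $\mathcal{B}_i$ are nonzero eigenvectors of $H_{i-1}$ with distinct characters, and they are invariant under $H_i$.

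We show by induction on $i$ that the products $f_1\cdots f_i$, where $f_j\in\mathcal{B}_j$, are linearly independent. A linear relation among them can be written as
$$
\sum_{f\in\mathcal{B}_i}a_ff=0,
$$
where each $a_f$ is a linear combination of the products $f_1\cdots f_{i-1}$. Each $a_f$ is invariant under $H_{i-1}$. So the terms $a_ff$ lie in different eigenspaces of $H_{i-1}$, and all of them vanish. As $Q$ is a domain, every $a_f$ is zero, and the relation is trivial by the induction hypothesis.

Thus we have at least $\prod\sqrt{m_i}=\sqrt{|N|}$ linearly independent products $f_1\cdots f_r$. They lie in $Q_t$, since $\sum h\log m_i=h\log|N|$.
\end{proof}

\begin{proposition}\label{p2}
Let $X$ be a rationally connected variety of dimension $n\geqslant1$ over $\F$, and let $N\subset\Bir(X)$ be a finite nilpotent group. Then
$$
|N|\leqslant\bigl(128\,n^2h(\F)\bigr)^{16n}.
$$
\end{proposition}

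\begin{proof}
We may assume that $h=h(\F)$ is finite. Apply Proposition~\ref{p1} to $N$, and let $N_0$ be the kernel of the action of $N$ on $\E$. If $d=n$, then $N=N_0$. Otherwise, by Remark~\ref{r3} and induction on $n$, the group $N/N_0$ has order at most $(128n^2h)^{16(n-d)}$. So it is enough to prove that
\begin{equation}\label{eq4.1}
|N_0|\leqslant(128n^2h)^{16d}.
\end{equation}

We may assume that $N_0$ is nontrivial. It acts faithfully on $H^0(Z,L)$ by Proposition~\ref{p1},\,(ii), and $h(\E)=h$ by Remark~\ref{r1}. Put $t=\lfloor h\log|N_0|\rfloor\geqslant1$. Lemma~\ref{l7} and Proposition~\ref{p1},\,(iii), give
$$
|N_0|\leqslant\bigl((t+1)(12nt)^d\bigr)^4\leqslant(12nt)^{8d}\leqslant\bigl(12nh\log|N_0|\bigr)^{8d}.
$$
Write $|N_0|=2^{8dx}$. Then $2^x\leqslant96n^2hx$. Since $x\leqslant\frac43\cdot2^{x/2}$ for all real $x$, we get $2^{x/2}\leqslant128n^2h$. This is~\eqref{eq4.1}.
\end{proof}

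\section{Large cyclotomic and $p$-adic fields}\label{s5}

For fixed $n$ the fibres in Proposition~\ref{p1} have bounded degree. We deduce from this that a large group acting on such a fibre comes mostly from a torus.

\begin{lemma}\label{l8}
There is a constant $c(n)$ with the following property. In the notation of Proposition~\ref{p1}, there is a torus $T$ over $\E$ with $\dim T\leqslant d$ such that $G_0$ has a subgroup of index at most $c(n)$ which embeds in $T(\E)$. If $\dim T=d$, then this subgroup can be chosen to have index at most $W(d)$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $n$. Put $V=H^0(Z,L)$, and let $\overline{Z}\subset\PP(V^*)$ be the image of $Z$. By Proposition~\ref{p1}, both $\dim V$ and the degree $\delta$ of $\overline{Z}$ are bounded, and the group $G_0\subset\GL(V)$ maps injectively to $\PGL(V)$. By Jordan's theorem $G_0$ has a normal abelian subgroup $A$ of bounded index.

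The linear span of $A$ in $\mathrm{End}(V)$ is a commutative semisimple $\E$-algebra. Its invertible elements form a torus. Let $H$ be the stabilizer of $\overline{Z}$ in this torus. The algebraic group $H$ contains $A$ and is normalized by $G_0$.

Over $\overline{\E}$, in a suitable basis, the above torus consists of the diagonal matrices in which certain entries are equal. The variety $\overline{Z}$ is the zero set of the space $I$ of forms of degree $\delta$ vanishing on it. So $H$ is the stabilizer of the line $\bigwedge^{\dim I}I$ in $\bigwedge^{\dim I}\mathrm{Sym}^\delta V$. Therefore $H$ is defined, inside the group of diagonal matrices, by equalities between some weights of $V$ and equalities between some weights of this exterior power. For bounded $\dim V$ and $\delta$ there are only finitely many such subgroups. Hence the number of connected components of $H$ is bounded.

Let $T\subset\PGL(V)$ be the image of the identity component of $H$. It is a torus normalized by $G_0$, and $G_0\cap T(\E)$ has bounded index in $G_0$. Since $\overline{Z}$ is geometrically irreducible and spans $\PP(V^*)$, a projective transformation acting trivially on it is trivial. So $T$ acts faithfully on $\overline{Z}$. A faithful action of a torus is generically free, whence $\dim T\leqslant d$.

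Assume that $\dim T=d$. Then $T$ has an open orbit in $\overline{Z}_{\overline{\E}}$, and this orbit is free. An element of $G_0$ which centralizes $T$ acts on this orbit as an element of $T$, and therefore lies in $T(\E)$. So the action on the character lattice of $T$ embeds $G_0/(G_0\cap T(\E))$ in $\GL_d(\Z)$.
\end{proof}

\begin{lemma}\label{l9}
Let $\F$ and $w$ be as in Theorem~\ref{t4},\,{\rm (i)} or {\rm (ii)}, with $w$ sufficiently large in terms of $n$. Let $\E$ be a field in which $\F$ is algebraically closed, and let $T$ be a torus of dimension $r\leqslant n$ over $\E$. Then the torsion subgroup of $T(\E)$ has order at most $w^r$.
\end{lemma}

\begin{proof}
Let $\Lambda\simeq\Z^r$ be the cocharacter lattice of $T$. The Galois group of $\E$ acts on $\Lambda$ through a finite group of order at most $W(n)$. For every $m$, the group $T[m]$ of $m$-torsion points of $T(\overline{\E})$ is the Galois module $\Lambda\otimes\mu_m$.

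Let $\F=\Q(\zeta_w)$. The torus $T$ splits over an extension of $\E$ of degree at most $W(n)$. Let $m$ be the number of roots of unity in this extension. Then $w$ divides $m$, and
$$
\varphi(m/w)\leqslant\varphi(m)/\varphi(w)=[\E(\zeta_m):\E]\leqslant W(n).
$$
So $m/w\leqslant a$ for a constant $a$ depending only on $n$. The torsion subgroup of $T(\E)$ lies in $T[m]$. Suppose that its order exceeds $w^r$. Then its index $i$ in $T[m]$ is less than $a^n$, and it contains $iT[w]=T[w']$, where $w'=w/\gcd(i,w)$. Since $\mu_{w'}\subset\E$, the Galois group acts trivially on $\Lambda/w'\Lambda$. For $w\geqslant3a^n$ we have $w'\geqslant3$. By Minkowski's lemma, an integer matrix of finite order which is congruent to the identity modulo $w'$ is the identity. So $T$ is split. As $w$ is even, $\E$ contains exactly $w$ roots of unity, and the torsion subgroup has order $w^r$. This is a contradiction.

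Let $\F=\Q_p$. By Remark~\ref{r1}, some element of $\Gal(\overline{\E}/\E)$ raises every root of unity of order prime to $p$ to the $p$th power. Let $\gamma$ be its action on $\Lambda$. The part of the torsion subgroup of order prime to $p$ embeds in the kernel of $p\gamma-1$ on $\Lambda\otimes\Q/\Z$. Since $\gamma$ has finite order, this kernel has order
$$
|\det(p\gamma-1)|\leqslant(p+1)^r.
$$
Some other element of $\Gal(\overline{\E}/\E)$ acts on $\mu_p$ with order $p-1$. If $T(\E)$ had a point of order $p$, then the action of this element on $\Lambda/p\Lambda$ would have an eigenvalue of order $p-1$. This is impossible when $p-1>W(n)$.
\end{proof}

\begin{example}\label{e1}
For $\F=\Q(\zeta_w)$ let $T_1=\mathbb{G}_m$. For $\F=\Q_p$ and $w=p+1$, let $T_1$ be the norm one torus of the unramified quadratic extension. In both cases $T_1$ is a rational curve, and $T_1(\F)$ contains a cyclic subgroup $C$ of order $w$. The group $\GL_n(\Z)$ acts faithfully on $T_1^n$ by group automorphisms and preserves $C^n$. The translations by $C^n$ and a subgroup of $\GL_n(\Z)$ of order $W(n)$ generate a subgroup of $\Cr_n(\F)$ of order $w^nW(n)$.
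\end{example}

\section{Proof of the main results}\label{s6}

\begin{proof}[Proof of Theorem~\ref{t3}]
We may assume that $h(\F)$ is finite. Put $\beta=128n^2h(\F)$. By Remark~\ref{r2}, every subquotient of $G$ acts faithfully on a rationally connected variety of dimension $n$ over $\F$, which can be taken smooth and projective. By Proposition~\ref{p2} and Theorem~\ref{t5}, the assumptions of Lemma~\ref{l3} hold with $B=\beta^{16n}$. Hence
$$
|G|\leqslant\beta^{224n}(8n)^{18n}\leqslant\beta^{250n}.
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
The upper bounds in (i) and (ii) follow from Theorem~\ref{t3} and Lemma~\ref{l1}. For the lower bound in (i), choose a power $w$ of $2$ with $D<w\leqslant2D$. The field $\Q(\zeta_w)$ has degree at most $D$, and we take the group~\eqref{eq1.2}. The algebraic closure of $\Q$ in a finitely generated field is a number field. So (iii) follows from (i), (ii) and the example~\eqref{eq1.1}.
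\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
Choose $w_0(n)$ so large that Lemma~\ref{l9} applies, $w_0(n)\geqslant c(n)$, and $w_0(n)\geqslant w_0(n')$ for all $n'<n$. Apply Proposition~\ref{p1} to $G$, and let $T$ be the torus given by Lemma~\ref{l8}. By Lemma~\ref{l9}, if $\dim T<d$, then
$$
|G_0|\leqslant c(n)w^{d-1}\leqslant w^d,
$$
and if $\dim T=d$, then $|G_0|\leqslant w^dW(d)$. By Remark~\ref{r3} and induction on $n$ we have $|G/G_0|\leqslant w^{n-d}W(n-d)$, where $W(0)=1$. Since $W(d)W(n-d)\leqslant W(n)$, we obtain $|G|\leqslant w^nW(n)$. Example~\ref{e1} shows that this bound is attained.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
Put $n=\ed_{\Q}(G)$. By definition, $G$ acts faithfully on a variety of dimension $n$ over $\Q$ which is dominated by a linear representation of $G$. This variety is rationally connected. If $n\geqslant\log|G|$, there is nothing to prove. Otherwise Corollary~\ref{c1},\,(i), gives
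$$
\log|G|\leqslant250n\log(768n^2)\leqslant250n\bigl(10+2\log\log|G|\bigr)\leqslant3000\,n\log\log|G|,
$$
because $\log\log|G|\geqslant1$.
\end{proof}

\end{document}
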